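\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\newcommand{\Comm}{\mathop{\rm Comm}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newtheorem*{introthompson}{Corollary~\ref{cor_thompson}}
\newtheorem*{intromain}{Theorem~\ref{thm_main}}
\newtheorem*{introamenable}{Theorem~\ref{thm_amenable}}

\begin{document}
\title{Loops in Schreier graphs and non-automaticity of Thompson's groups $F$, $T$ and $V$}
\author{Claude}
\date{Autonomous unpublished manuscript}
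\maketitle

\begin{abstract}
Thompson's groups $F$, $T$ and $V$ are shown not to be automatic, even in the asynchronous sense. In particular, this answers the question of Guba and Sapir on the automaticity of $F$. The same conclusion is obtained for every finitely generated group of homeomorphisms of the interval or the circle that has nontrivial elements supported in every open set. The proof compares loops in a word acceptor with the dynamics of single elements. As another application of the method we prove that every amenable automatic group is virtually abelian.
\end{abstract}

\section*{Introduction}

A group is automatic if it has a regular language of normal forms in which neighboring elements are represented by paths that stay uniformly close in the Cayley graph. The theory of these groups was developed in~\cite{epstein}. They include hyperbolic groups, braid groups and mapping class groups. Whether Thompson's group $F$ belongs to this class has been open since the 1990s, when the question was posed by Guba and Sapir (see~\cite{guba_s:diagram,guba_s:regular}).

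The usual obstructions do not apply to $F$. An automatic group is of type $FP_\infty$, has at most quadratic Dehn function, and has a regular language of unique normal forms. These three properties were established for $F$ by Brown and Geoghegan~\cite{brown_g}, by Guba~\cite{guba:quadratic}, and by Guba and Sapir~\cite{guba_s:regular}, respectively. Migliorini~\cite{migliorini} proved that the Dehn function of $T$ is quadratic as well, and Lorrain~\cite{lorrain} recently obtained a sextic bound for $V$. Several weaker forms of automaticity are known to hold: $F$ is 1-counter graph automatic~\cite{elder_t} and autostackable~\cite{corwin}, and $T$ is asynchronously combable~\cite{funar_k}.

The earlier negative results concern special normal forms over the standard generating set $\{x_0,x_1\}$. Cleary, Elder and Taback~\cite{cleary_et} showed that no regular language of geodesics represents all elements of $F$. Hauze~\cite{hauze} excluded automatic structures in which every element has a representative whose length is within an additive constant of the geodesic length. We settle the question with no restriction on the generators or on the language.

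\begin{introthompson}
Thompson's groups $F$, $T$ and $V$ are not asynchronously automatic. In particular, they are not automatic.
\end{introthompson}

This is a special case of a more general statement. An action is called \emph{micro-supported} if every nonempty open set contains the support of a nontrivial element.

\begin{intromain}
Let $G$ be a finitely generated micro-supported group of homeomorphisms of the interval or of the circle, or a finitely generated micro-supported subgroup of a Higman--Thompson group $V_{d,r}$. Then $G$ is not asynchronously automatic.
\end{intromain}

The dynamics in our proof has a parallel in Savchuk's description~\cite{savchuk} of the Schreier graphs of $F$ on the orbits of points of the Cantor set. A generator changes only a bounded prefix of a sequence, so these graphs are assembled from repeated copies of the same hanging trees. The graph of a rational point has a nontrivial loop, which unwinds to a periodic ray when one passes to limits of nearby graphs. Every element of infinite order has a power that runs around such a loop, and therefore carries small cones away along a ray. Subgroups supported on these cones can be placed as far along the ray as we wish. For finitely many rays they can be chosen to commute.

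A word acceptor also has loops, and they unwind to periodic rays in the Cayley graph. We use them to divide an asynchronously automatic group into finitely many pieces, each with a ray of its own, so that two elements of one piece never differ by an element placed far along that ray. A count in a product of commuting sets shows that Thompson's groups have no such partition.

The use of loops to produce elements of infinite order goes back to Gilman~\cite{gilman}, and rays in automatic structures were studied by Neumann and Shapiro~\cite{neumann_s}. The facts that we need about the dynamics of a single element are also known. The new ingredient is the partition, which is constructed in Theorem~\ref{thm_partition}.

A piece of this partition tends to have many disjoint translates, so the method also detects nonamenability. Automatic groups that are nilpotent~\cite[Chapter~8]{epstein}, or more generally polycyclic~\cite{harkins}, are known to be virtually abelian. We extend this to all amenable groups, for which we know of no earlier proof.

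\begin{introamenable}
Every amenable automatic group is virtually abelian.
\end{introamenable}

This theorem does not cover $F$, whose nonamenability was recently proved in~\cite{openai}. We make no use of that result.

The paper is organized in five sections. Section~\ref{sec_definitions} recalls Thompson's groups and automatic structures. Section~\ref{sec_loops} deals with the orbits of a single element. The partition of an asynchronously automatic group is constructed in Section~\ref{sec_partition} and applied to Thompson's groups in Section~\ref{sec_main}. Amenable groups are treated in Section~\ref{sec_amenable}.

\section{Thompson's groups and automatic structures}
\label{sec_definitions}

\begin{definition}
The group $F$ consists of the increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints, all dyadic, and with slopes in $2^{\mathbb Z}$. The group $T$ consists of the homeomorphisms of $\mathbb R/\mathbb Z$ of the same kind that preserve the set of dyadic points.
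\end{definition}

Fix $d\geq2$ and $r\geq1$. We consider words whose first letter lies in $\{1,\ldots,r\}$ and whose other letters lie in $X=\{0,\ldots,d-1\}$. The infinite words of this form make up a Cantor set $\Omega_{d,r}$. The \emph{cone} $[u]$ of a nonempty finite word $u$ is the set of infinite words beginning with $u$. A \emph{prefix replacement} is a map $[u]\to[u']$ of the form $uw\mapsto u'w$.

\begin{definition}
The \emph{Higman--Thompson group} $V_{d,r}$ consists of the homeomorphisms of $\Omega_{d,r}$ that act by a prefix replacement on each member of some finite partition into cones. Thompson's group $V$ is $V_{2,1}$.
\end{definition}

The groups $F$, $T$ and $V$ are finitely generated~\cite{cannon_fp}, and the actions above are micro-supported. Every nonempty open subset of the circle or of the Cantor set contains infinitely many disjoint nonempty open sets. Hence it contains the supports of infinitely many elements of any micro-supported group.

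\begin{notation}
Groups act on the right, and $\supp(g)=\{x: xg\neq x\}$. Thus
\begin{equation}
\label{eqn_support}
\supp(hgh^{-1})=\supp(g)h^{-1},
\end{equation}
and homeomorphisms with disjoint supports commute. For an element $t$ of infinite order in a group $G$ we put
\[\Comm(t)=\{c\in G:\ c^{-1}t^pc=t^{p'}\text{ for some nonzero integers }p,p'\}.\]
This is a subgroup of $G$, the commensurator of $\langle t\rangle$.
\end{notation}

Let $A$ be a finite alphabet whose letters represent a set of monoid generators of $G$. We write $\dist$ for the left-invariant word metric defined by these generators and their inverses, and $B(R)$ for the ball of radius $R$ around the identity. A word $w\in A^*$ has length $|w|$ and \emph{value} $\bar w\in G$. We denote by $w(i)$ the value of its prefix of length $i$, with $w(i)=\bar w$ for $i\geq|w|$.

Two words $w,w'$ \emph{synchronously $k$-fellow travel} if $\dist(w(i),w'(i))\leq k$ for all $i$. They \emph{asynchronously $k$-fellow travel} if there is a sequence of pairs $(i_s,j_s)$ going from $(0,0)$ to $(|w|,|w'|)$, in which each coordinate grows by $0$ or $1$ at every step, such that $\dist(w(i_s),w'(j_s))\leq k$ for all $s$. We call such a sequence a \emph{coupling}.

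\begin{definition}
\label{def_automatic}
A group $G$ is \emph{automatic} (respectively, \emph{asynchronously automatic}) if there are an alphabet $A$ as above, a regular language $L\subset A^*$ representing every element of $G$, and a constant $k$, such that any two words of $L$ with values at distance at most $1$ synchronously (respectively, asynchronously) $k$-fellow travel.
\end{definition}

In the synchronous case this is equivalent to the definition by multiplier automata~\cite[Theorem~2.3.5]{epstein}. In the asynchronous case we only need to know that the definition by two-tape automata~\cite[Chapter~7]{epstein} implies ours. An accepting run of a multiplier gives a coupling. Every initial part of this run can be completed to some accepting run in a bounded number of steps, and this bounds the distances along the coupling.

Two couplings that share a word can be composed, after inserting pauses so that they traverse this word in the same way. So in both cases, for every integer $D\geq1$,
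\begin{equation}
\label{eqn_fellow}
w,w'\in L,\quad \dist(\bar w,\bar w')\leq D\quad\Longrightarrow\quad w\text{ and }w'\text{ $kD$-fellow travel.}
\end{equation}

A \emph{word acceptor} is a deterministic finite automaton recognizing $L$, from which all states not lying on an accepting path have been removed. A \emph{loop} at a state $q$ is a word, possibly empty, that labels a path from $q$ to $q$.

\section{Loops in Schreier graphs and thin sets}
\label{sec_loops}

The orbital Schreier graph of an action has the points of an orbit as vertices, with an edge from $x$ to $xs$ for each generator $s$. In the terminology of~\cite{savchuk}, the next proposition says that a power of any element of infinite order goes around the nontrivial loop in the graph of a rational point $uv^\infty$. The statement is well known from Brin's analysis of revealing pairs~\cite{brin}. We prove it by following a trajectory until a prefix repeats.

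\begin{proposition}
\label{prop_loop}
Let $s\in V_{d,r}$ have infinite order. There are $p\geq1$ and nonempty words $u,v$ such that $(uw)s^p=uvw$ for all $w\in X^\omega$.
\end{proposition}

\begin{proof}
Give each cone $[u]$ measure $d^{-|u|}$. If $g$ acts near $x$ by replacing a prefix $u$ with $u'$, put $\delta(x,g)=|u'|-|u|$. This is well defined, because $g$ multiplies measure near $x$ by $d^{-\delta(x,g)}$. We have $\delta(x,gh)=\delta(x,g)+\delta(xg,h)$. Write $\delta_n(x)=\delta(x,s^n)$ for $n\geq0$.

Choose $\ell\geq1$ so that $s$ is a prefix replacement on the cone of each word of length $\ell$. Induction on $n$ gives the following observation.
\begin{itemize}
\item[($*$)] If $x\in[u]$ and $|u|+\delta_i(x)\geq\ell$ for $0\leq i<n$, then $s^n$ acts on all of $[u]$ by replacing $u$ with a word of length $|u|+\delta_n(x)$.
\end{itemize}

Suppose first that the numbers $\delta_n(x)$ are unbounded above. Let $M$ be the number of words of length $\ell$, and let $C\geq1$ bound $|\delta_1|$. Choose $x$ and $n$ with $\delta_n(x)>MC$. For each $h=0,C,\ldots,MC$ take the last time $i\leq n$ at which $\delta_i(x)\leq h$. It satisfies $h-C<\delta_i(x)\leq h$, so these $M+1$ times are distinct. For two of them, say $i<j$, the points $xs^i$ and $xs^j$ begin with the same word $u$ of length $\ell$. Since $\delta_{i'}(x)>\delta_i(x)$ for $i<i'\leq n$, we can apply ($*$) to the point $xs^i$. It shows that $s^{j-i}$ acts on $[u]$ by replacing $u$ with a longer word. This word is a prefix of $xs^j$, so it has the form $uv$, as required.

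It remains to show that the numbers $\delta_n(x)$ are indeed unbounded above. If $|\delta_n(x)|\leq D$ for all $x$ and $n$, then by ($*$) each $s^n$ replaces every prefix of length $\ell+D$ with a word of length at most $\ell+2D$. There are only finitely many such maps, whereas $s$ has infinite order.

Finally, suppose that the numbers $\delta_n(x)$ are unbounded below. As $\delta(xs^n,s^{-n})=-\delta_n(x)$, the case already treated applies to $s^{-1}$ and gives $(uw)s^{-p}=uvw$ for suitable $p,u,v$. Let $a\in X$ differ from the first letter of $v$. The cones $[ua]s^{-pj}=[uv^ja]$, $j\geq0$, are pairwise disjoint. Hence so are the sets $[ua]s^{pj}$, $j\geq0$, and their measures tend to zero. These measures are the integrals of $d^{-\delta_{pj}}$ over $[ua]$. Thus the numbers $\delta_n(x)$ are unbounded above in this case too.
\end{proof}

To treat irrational rotations along with the other elements, we use a weak version of the notion of a wandering set.

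\begin{definition}
A set $E$ is \emph{thin} for a homeomorphism $t$ if for every $x\in E$ and every $p\geq1$ there is $j\in\mathbb Z$ such that neither $xt^{pj}$ nor $xt^{p(j+1)}$ lies in $E$.
\end{definition}

A thin set contains no periodic point of $t$, as one sees by taking $p$ to be the period. If the sets $Et^{ej}$, $j\in\mathbb Z$, are pairwise disjoint for some $e\geq1$, then $E$ is thin for $t$. Indeed, in this case $xt^i\in E$ for at most one $i$ in each residue class modulo $e$.

\begin{proposition}
\label{prop_comm}
Let $G$ be a group of homeomorphisms, let $t\in G$ have infinite order, and let $E$ be thin for $t$. If $c\in G$ is nontrivial and $\supp(c)\subset E$, then $c\notin\Comm(t)$.
\end{proposition}

\begin{proof}
Suppose that $c^{-1}t^pc=t^{p'}$, where we may assume $p\geq1$. Take $x\in\supp(c)$ and choose $x'=xt^{pj}$ so that $x'$ and $x't^p$ lie outside $E$. Both points are fixed by $c$, so $x't^{p'}=x't^p$. Since $x$ is not periodic, $p'=p$. Thus $t^p$ commutes with $c$ and preserves its support. This gives $x'\in\supp(c)\subset E$, a contradiction.
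\end{proof}

We order $\Omega_{d,r}$ lexicographically, and we order the circle by identifying it with $[0,1)$. Our groups need not preserve these orders. A subset is \emph{convex} if it contains all points lying between any two of its points. Cones are convex, and so are open arcs that do not contain $0$.

\begin{proposition}
\label{prop_thin}
Let $t$ be a homeomorphism of the circle or an element of $V_{d,r}$, and suppose that $t$ has infinite order. For every $m\geq1$ there are pairwise disjoint nonempty open sets $E_1,\ldots,E_m$ such that
\begin{itemize}
\item[($a$)] each $E_j$ is thin for $t$;
\item[($b$)] for infinitely many $n\geq1$, all the sets $E_1t^{-n},\ldots,E_mt^{-n}$ are convex.
\end{itemize}
\end{proposition}

\begin{proof}
If $t\in V_{d,r}$, apply Proposition~\ref{prop_loop} to $s=t^{-1}$. Choose $a\in X$ different from the first letter of $v$, and put $E_j=[uv^ja]$ for $j\geq1$. These cones are pairwise disjoint, and $E_jt^{-pn}=E_{j+n}$ for $n\geq0$. Both claims follow.

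Now let $t$ act on the circle. We first find $m+1$ disjoint thin open arcs. If $t$ has a periodic point, then some power $t^e\neq1$ with $e\geq1$ preserves orientation and has a fixed point. Take a point $x$ moved by $t^e$, and consider the open arc between $x$ and $xt^e$ inside the component of $\supp(t^e)$ containing $x$. Its images under the powers of $t^e$ are pairwise disjoint, so any $m+1$ disjoint open subarcs will do.

If $t$ has no periodic point, then it preserves orientation. By Poincar\'e's theorem there are an irrational $\theta$ and a continuous monotone map $\varphi$ of degree one from the circle onto itself with $\varphi(xt)=\varphi(x)+\theta$. Let $J$ be an open arc of length less than $\frac12$. For each $p\geq1$ the complement of $J\cup(J-p\theta)$ has nonempty interior, so it meets every orbit of the rotation by $p\theta$. Hence the open arc $\varphi^{-1}(J)$ is thin. We take the preimages of $m+1$ disjoint arcs of this kind.

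In both cases, for each $n$ at most one of our $m+1$ arcs has an image under $t^{-n}$ containing $0$. So we can discard one arc in such a way that ($b$) holds for the remaining ones.
\end{proof}

\section{Loops in the word acceptor}
\label{sec_partition}

In this section $G$ is an arbitrary asynchronously automatic group. We fix $L$ and $k$ as in Definition~\ref{def_automatic}, together with a word acceptor having $Q$ states. An element of $G$ may have many representatives in $L$. Call a state \emph{active} if the value of some loop at this state has infinite order.

\begin{proposition}
\label{prop_inactive}
The loops at an inactive state have only finitely many values.
\end{proposition}

\begin{proof}
Let $q$ be inactive. Fix a word $u$ leading from the initial state to $q$ and a word $v$ leading from $q$ to an accepting state. For any loop $y$ at $q$ there is $p\geq1$ with $\bar y^p=1$. The words $uy^pv$ and $uv$ belong to $L$ and have the same value, so they $k$-fellow travel. Therefore $\bar u\bar y$ lies in the $k$-neighborhood of the finite path labeled by $uv$. This neighborhood does not depend on $y$.
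\end{proof}

\begin{theorem}
\label{thm_partition}
Let $G$ be an asynchronously automatic group. There are a partition
\[G=P_0\sqcup P_1\sqcup\cdots\sqcup P_m\]
with $P_0$ finite, and elements $t_1,\ldots,t_m$ of infinite order, with the following property. For every $i\geq1$ and every $c\in G\setminus\Comm(t_i)$,
\[t_i^{\,n}c\,t_i^{-n}\notin P_i^{-1}P_i\quad\text{for all sufficiently large }n.\]
\end{theorem}

\begin{proof}
For each $g\in G$ choose a shortest word $w_g\in L$ with value $g$. By Proposition~\ref{prop_inactive} there is $M\geq1$ such that the loops at any inactive state have at most $M$ values. The accepting path of $w_g$ visits each inactive state at most $M$ times. Otherwise two of the loops starting at the first visit would have the same value, and we could shorten $w_g$ by deleting a nonempty loop of value $1$.

Let $P_0$ consist of those $g$ for which this path visits no active state. Then $|w_g|<QM$, so $P_0$ is finite. For any other $g$ write $w_g=u_gv_g$, cutting the path at its last visit to an active state $q_g$. Then $|v_g|\leq QM$, so the pair $(q_g,v_g)$ takes finitely many values. Let $P_1,\ldots,P_m$ be the classes of elements having the same pair.

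Fix one class $P$, with pair $(q,v)$. Choose a loop $y$ at $q$ whose value has infinite order, and assign to $P$ the element
\[t=\bar v^{-1}\bar y\bar v.\]
For every $g\in P$ and $n\geq0$ the word $u_gy^nv$ belongs to $L$ and has value $gt^n$. Put $R=|y|+|v|$. The point $\bar u_g$ is within $R$ of $g$. Every point of the path of $u_gy^nv$ from $\bar u_g$ onward is within $R$ of one of the points $\bar u_g\bar y^j\bar v=gt^j$.

Let $c\notin\Comm(t)$, and suppose that $g^{-1}g'=t^nct^{-n}$ for some $g,g'\in P$ and $n\geq0$. Then $g't^n=gt^nc$. By~\eqref{eqn_fellow} the words $u_gy^nv$ and $u_{g'}y^nv$ asynchronously $K$-fellow travel, where $K=k\dist(1,c)$ does not depend on $n$, $g$ or $g'$. Consider the first pair $(i_s,j_s)$ of a coupling for which
\[i_s\geq|u_g|\quad\text{and}\quad j_s\geq|u_{g'}|.\]
At least one of these inequalities is an equality. Consequently, for some $j$,
\[\dist(g,g't^j)\leq K+2R\quad\text{or}\quad\dist(g',gt^j)\leq K+2R.\]
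Now $g^{-1}g't^j=t^nct^{j-n}$ and $g'^{-1}gt^j=t^nc^{-1}t^{j-n}$. So one of the cosets $t^nc\langle t\rangle$ and $t^nc^{-1}\langle t\rangle$ meets the ball $B(K+2R)$.

The cosets $t^nc\langle t\rangle$, $n\geq0$, are pairwise distinct, since the equality of two of them would give $c^{-1}t^pc\in\langle t\rangle$ with $p\neq0$. The same holds with $c^{-1}$ in place of $c$. A finite ball meets only finitely many cosets, so only finitely many $n$ can occur.
\end{proof}

For example, take the language of reduced words in the free group on $a,b$. Let $P$ be the set of words ending in $a$, and let $t=a$. A word of $P$ multiplied by $a^nba^{-n}$, $n\geq1$, ends in $a^{-1}$ and so leaves $P$. Theorem~\ref{thm_partition} says that a part of this behavior is present in every asynchronously automatic group.

\section{Non-automaticity of Thompson's groups}
\label{sec_main}

The following selection argument is the usual greedy choice of disjoint intervals.

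\begin{proposition}
\label{prop_selection}
Let each of $\mathcal E_1,\ldots,\mathcal E_m$ be a family of $m$ pairwise disjoint nonempty convex subsets of a linearly ordered set. Then one can choose a member of each family so that the $m$ chosen sets are pairwise disjoint.
\end{proposition}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. For a set $E$ let $E^\downarrow$ be the set of points not exceeding some point of $E$. Sets of this form are linearly ordered by inclusion. Among the leftmost members of the families choose one, $E$, for which $E^\downarrow$ is smallest. We may assume that it comes from $\mathcal E_m$. If $E'$ is the leftmost member of $\mathcal E_i$, $i<m$, then all other members of $\mathcal E_i$ are disjoint from $E'^\downarrow$, and hence from $E$. Delete the leftmost members of $\mathcal E_1,\ldots,\mathcal E_{m-1}$ and apply the induction hypothesis.
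\end{proof}

\begin{theorem}
\label{thm_main}
Let $G$ be a finitely generated micro-supported group of homeomorphisms of the interval or of the circle, or a finitely generated micro-supported subgroup of a Higman--Thompson group $V_{d,r}$. Then $G$ is not asynchronously automatic.
\end{theorem}

\begin{proof}
Identifying the ends of the interval reduces the first case to that of the circle. Suppose that $G$ is asynchronously automatic, and take $P_0,\ldots,P_m$ and $t_1,\ldots,t_m$ from Theorem~\ref{thm_partition}. Since $G$ is infinite, $m\geq1$.

For each $i\geq1$ let $E_{i1},\ldots,E_{im}$ be the sets given by Proposition~\ref{prop_thin} for $t_i$. Choose a set $B_{ij}$ of $m+1$ elements of $G$ supported in $E_{ij}$. If $b,b'\in B_{ij}$ are distinct, then $b^{-1}b'\notin\Comm(t_i)$ by Proposition~\ref{prop_comm}. There are finitely many such quotients. By Theorem~\ref{thm_partition} and Proposition~\ref{prop_thin}($b$), we can therefore choose $n_i$ so that all the sets $E_{ij}t_i^{-n_i}$ are convex and
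\begin{equation}
\label{eqn_forbidden}
t_i^{\,n_i}b^{-1}b'\,t_i^{-n_i}\notin P_i^{-1}P_i\quad\text{for all $j$ and all distinct }b,b'\in B_{ij}.
\end{equation}

Proposition~\ref{prop_selection} gives indices $j(1),\ldots,j(m)$ for which the sets $E_{i\,j(i)}t_i^{-n_i}$ are pairwise disjoint. Put
\[C_i=t_i^{\,n_i}B_{i\,j(i)}\,t_i^{-n_i}.\]
By~\eqref{eqn_support}, elements of $C_i$ commute with elements of $C_{i'}$ whenever $i\neq i'$. As $P_0$ is finite and $G$ is infinite, there is $h\in G$ such that the finite set $hC_1\cdots C_m$ misses $P_0$.

Give a tuple $(c_1,\ldots,c_m)\in C_1\times\cdots\times C_m$ the color $i$ if $hc_1\cdots c_m\in P_i$. Suppose that two tuples differ only in the $i$-th coordinate, where they have entries $c_i\neq c_i'$. The corresponding products $g,g'$ satisfy $g^{-1}g'=c_i^{-1}c_i'$. By~\eqref{eqn_forbidden}, the two tuples cannot both have color $i$.

Thus a tuple of color $i$ is determined by its coordinates other than the $i$-th, and each color is used at most $(m+1)^{m-1}$ times. There are $m$ colors and $(m+1)^m$ tuples, so
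\[(m+1)^m\leq m(m+1)^{m-1},\]
which is false.
\end{proof}

The last count is a standard one, familiar from hat-guessing problems and from Sierpi\'nski's decompositions of Cartesian products.

\begin{corollary}
\label{cor_thompson}
Thompson's groups $F$, $T$ and $V$ are not asynchronously automatic. In particular, they are not automatic.
\end{corollary}

Theorem~\ref{thm_main} applies equally to the Higman--Thompson groups $F_{d,r}$, $T_{d,r}$ and $V_{d,r}$, to the finitely generated groups of Stein~\cite{stein}, and to the group of Lodha and Moore~\cite{lodha_m}. Its proof depends on a linear order, through Proposition~\ref{prop_selection}. For the higher-dimensional groups $nV$ of~\cite{brin} the images of a small box may be long strips that cross each other, and we leave this case open.

\begin{problem}
Can a group $nV$ with $n\geq2$ be asynchronously automatic?
\end{problem}

\section{Application to amenable groups}
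\label{sec_amenable}

In an amenable group an invariant measure can replace the finite product used above. The additional difficulty is that the last loops of a normal form may be central, and then they give no information. We will pass over these loops and use an earlier one.

\begin{theorem}
\label{thm_amenable}
Every amenable automatic group is virtually abelian.
\end{theorem}

\begin{proof}
Let $G$ be such a group, and let $\mu$ be a right-invariant finitely additive probability measure defined on all subsets of $G$. By~\cite[Theorem~2.5.1]{epstein}, every automatic group has an automatic structure in which each element $g$ has exactly one representative $w_g$. Fix such a structure $L$, with constant $k$, and a word acceptor with $Q$ states.

Let $Z$ be the normal subgroup of elements with finite conjugacy class. Call an element \emph{essential} if none of its positive powers lies in $Z$. Call a state essential if some loop at this state has an essential value.

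\smallskip
\noindent\emph{Step 1: inessential states.} Let $\alpha,\beta$ be nonempty loops at an inessential state $q$. Some power $\bar\alpha^p$, $p\geq1$, lies in $Z$. Its centralizer has finite index, and so contains some power $\bar\beta^{p'}$, $p'\geq1$. The loops $\alpha^p\beta^{p'}$ and $\beta^{p'}\alpha^p$ have the same value. By uniqueness of representatives they are the same word. Commuting nonempty words have the same primitive root, so all loops at $q$ are powers of a single word $\rho_q$. Some positive power $z_q$ of $\bar\rho_q$ lies in $Z$. If there is no nonempty loop at $q$, we take $\rho_q$ empty.

Let $N\subset Z$ be the normal closure of the elements $z_q$. It is generated by finitely many elements of $Z$, so its centralizer $G_0$ is a normal subgroup of finite index in $G$. If $N$ has finite index, then $N\cap G_0$ is an abelian subgroup of finite index and we are done. We assume that $N$ has infinite index and derive a contradiction.

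The loops at inessential states have finitely many values modulo $N$. Any path in the acceptor is a concatenation of at most $Q$ loops separated by single edges: cut at the last visit to its first state, follow one edge, and repeat. Hence there is a finite set $\Phi\subset G/N$ containing the image of the value of every path whose states, except possibly the first one, are all inessential.

\smallskip
\noindent\emph{Step 2: a class of positive measure.} The elements $g$ for which $w_g$ visits no essential state lie in finitely many cosets of $N$. They form a set of measure zero. For any other $g$ write $w_g=u_gv_g$, cutting at the last visit to an essential state $q_g$. The pair $(q_g,\bar v_gN)$ takes finitely many values, so it is constant on a set $P$ with $\mu(P)>0$.

Choose a loop $y$ with essential value at the state belonging to $P$. After replacing it by a power we may assume that $\bar y\in G_0$. The element
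\[t=\bar v_g^{-1}\bar y\bar v_g\]
is essential and lies in $G_0$. It is the same for all $g\in P$, since $G_0$ centralizes $N$. As before, $u_gy^nv_g$ belongs to $L$ and has value $gt^n$.

Let $H$ be the subgroup of elements that commute with some positive power of $t$. It contains $t$ and $N$. If $H$ had finite index, it would be finitely generated and would centralize a single positive power of $t$. This is impossible, as $t$ is essential. So we can choose $b_1,\ldots,b_M$ in distinct right cosets of $H$, with $M\mu(P)>1$.

For each $n\geq0$ the sets $Pt^nb_1,\ldots,Pt^nb_M$ cannot be pairwise disjoint. Therefore there are $g,g'\in P$ and $i\neq j$, depending on $n$, such that
\begin{equation}
\label{eqn_overlap}
g't^n=gt^nc,\qquad c=b_ib_j^{-1}\notin H.
\end{equation}

\smallskip
\noindent\emph{Step 3: comparing the two paths.} Write $u,v,u',v'$ for $u_g,v_g,u_{g'},v_{g'}$. Exchanging $g$ and $g'$ and inverting $c$ if necessary, we assume that $|u|\leq|u'|$. By~\eqref{eqn_fellow} and~\eqref{eqn_overlap}, the words
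\[w=uy^nv\quad\text{and}\quad w'=u'y^nv'\]
synchronously $K$-fellow travel, with $K$ independent of $n$. Put
\[S=|\Phi|\cdot|B(K)|,\qquad K'=K+S|y|,\]
and take $n\geq\max\{S,|B(K')|\}$.

From time $|uy^n|$ onward, the path of $w$ visits at most $|\Phi|$ cosets of $N$. Hence from that time onward the path of $w'$ visits at most $S$ cosets. But the $S+1$ points $\bar u'\bar y^j$, $n-S\leq j\leq n$, lie in distinct cosets, because $\bar y$ is essential. So $w'$ reaches the first of them before time $|uy^n|$. This means that
\[0\leq|u'|-|u|<S|y|.\]
Comparing the two paths at time $|uy^j|$, we obtain
\[\dist(\bar u\bar y^j,\bar u'\bar y^j)\leq K'\qquad\text{for }0\leq j\leq n.\]
Thus the $n+1$ elements $\bar y^{-j}\bar u^{-1}\bar u'\bar y^j$ lie in $B(K')$, and two of them coincide. So $\bar u^{-1}\bar u'$ commutes with a positive power of $\bar y$. Conjugating by $\bar v$, we find that $H$ contains
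\[\bar v^{-1}\bar u^{-1}\bar u'\bar v=(g^{-1}g')(\bar v'^{-1}\bar v)=(t^nct^{-n})(\bar v'^{-1}\bar v).\]
Both $t$ and $\bar v'^{-1}\bar v\in N$ belong to $H$. Hence $c\in H$, contrary to~\eqref{eqn_overlap}.
\end{proof}

\begin{corollary}
Every automatic group of exponential growth is nonamenable.
\end{corollary}

\begin{remark}
Unlike Theorem~\ref{thm_main}, Theorem~\ref{thm_amenable} does not extend to asynchronous structures. The solvable group $\langle a,b\mid b^{-1}ab=a^2\rangle$ is asynchronously automatic~\cite[Section~7.4]{epstein}. This is consistent with Theorem~\ref{thm_partition}, since $\Comm(a)$ is the whole group.
\end{remark}

\end{document}
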